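\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\la}{\mathbf{a}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title[Finiteness properties of cells]{Coxeter groups with finitely many left cells or with finite two-sided cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible Coxeter group has finitely many Kazhdan--Lusztig left cells if and only if it is finite, affine or universal, as conjectured by Belolipetsky and Gunnells. For irreducible groups that are neither finite nor affine, we show that the two-sided cells are the fibres of Lusztig's $\la$-function. We determine the finite ones whenever the group has an infinite proper parabolic subgroup, and in particular in rank at least six. They all have $\la$-value at most 3.
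\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the partition of an infinite Coxeter group $W$ into Kazhdan--Lusztig cells \cite{KL}, together with Lusztig's function $\la:W\to\Z_{\ge0}$, which is constant on cells. All Coxeter groups have finite rank and all Hecke algebras have equal parameters. Two basic finiteness questions arise. When does $W$ have only finitely many left cells, and which of its two-sided cells are finite? Lusztig answered both for affine Weyl groups: there are finitely many left cells \cite{L87}, and the finite two-sided cells correspond to the distinguished unipotent classes of the dual group \cite{L89}. We study the remaining irreducible infinite groups, which we call \emph{indefinite}.

Both questions concern Lusztig's asymptotic ring $J$. The first asks when $J$ has a unit, and the second asks which of its cell summands are multi-fusion rings. For the first, B\'edard \cite{Bed} and Belolipetsky \cite{Bel} found reflection groups of the hyperbolic plane with infinitely many left cells. Belolipetsky and Gunnells \cite[Section 4.2]{BG} conjectured that every indefinite group has infinitely many left cells unless it is \emph{universal}, meaning that $m(s,t)=\infty$ for all $s\ne t$. Assuming positivity and boundedness, they proved this when there are generators with $m(s,t_1)=m(s,t_2)=\infty$ and $m(t_1,t_2)<\infty$. The lowest two-sided cell has since been analysed for complete diagrams \cite{Xie17} and in rank three \cite{Gao}.

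For the second question, put $\Omega_n=\{w\in W:\la(w)=n\}$. Following Green and Xu \cite{GX}, call $W$ \emph{$\la(n)$-finite} if $\Omega_n$ is finite. The $\la(1)$-finite groups were classified by Lusztig \cite{L83} and the $\la(2)$-finite groups in \cite{GX}, where the next case was posed as a problem. Rogel and Thiel \cite{RT} point out the lack of a general classification of finite cells.

Our first theorem proves the conjecture of Belolipetsky and Gunnells.

\begin{thm}\label{left}
An irreducible Coxeter group has finitely many left cells if and only if it is finite, affine or universal. In every other case the lowest two-sided cell contains infinitely many left cells.
\end{thm}

The second describes the two-sided cells and their order.

\begin{thm}\label{fibres}
Let $W$ be indefinite and let $x,y\in W$. Then $x\le_{LR}y$ if and only if $\la(x)\ge\la(y)$. Thus the two-sided cells of $W$ are the nonempty sets $\Omega_n$, and they are totally ordered.
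\end{thm}

This fails for finite and affine groups, for instance in types $D_4$ and $\tilde D_4$. For indefinite groups it confirms the expectation of Xi \cite{Xi} that the longest elements of isomorphic finite parabolic subgroups lie in the same two-sided cell.

To state the third theorem, let $E_{q,r}$ be the simply laced tree with one trivalent vertex and arms of $1$, $q$ and $r$ further vertices, and put $E_r=E_{2,r-4}$. Let $F_r$ and $H_r$ be the paths on $r$ vertices with edge weights $3,4,3,\dots,3$ and $5,3,\dots,3$, respectively.

\begin{thm}\label{finite}
Let $W$ be indefinite with Coxeter diagram $G$. Suppose that $W$ has an infinite proper parabolic subgroup, as is always the case in rank at least $6$. Then the finite two-sided cells of $W$ are exactly the following:
\begin{enumerate}
\item $\Omega_0=\{1\}$;
\item $\Omega_1$, if $G$ is a tree with finite edge weights, at most one of which exceeds $3$;
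\item $\Omega_2$, if $G$ is of the form $E_{q,r}$, $F_r$ or $H_r$;
\item $\Omega_3$, if $G$ is of the form $E_r$.
\end{enumerate}
In particular, for every $n\ge4$ the set $\Omega_n$ is empty or infinite.
\end{thm}

\begin{remark}\label{scope}
The finiteness criteria for $\Omega_1$ and $\Omega_2$ are those of \cite{L83} and \cite{GX}, and the cells in $\Omega_2$ for $\la(2)$-finite groups were found in \cite{GX2}. The hypothesis of Theorem \ref{finite} excludes only the compact hyperbolic simplex groups. These are the hyperbolic triangle groups with finite weights, whose cells are described in \cite{GaoXie,Xie21}, and fourteen groups of rank 4 or 5. We do not classify the finite cells of those fourteen groups. Theorems \ref{left} and \ref{fibres} have no such exceptions.
\end{remark}

The proofs combine four ingredients.
\begin{enumerate}
\item We show that $\la(w)$ is the lowest degree in which the Kazhdan--Lusztig element of $w$, specialized to the group algebra, acts nontrivially on polynomials. For Weyl groups this goes back to Joseph's work on Goldie rank polynomials \cite{Jos}. Our proof uses the Hodge theory of Soergel bimodules.
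\item An indefinite group is Zariski dense in an orthogonal group \cite{BH}, so it acts irreducibly on the harmonic polynomials of each degree. This gives Theorem \ref{fibres}. Differentiating harmonic polynomials then shows that finiteness properties of the single cell $\Omega_n$ pass to \emph{all} cells of $\la$-value at most $n$ in suitable parabolic subgroups.
\item Theorem \ref{finite} is thereby reduced to known results and two calculations, in types $E_r$ and $H_5$.
\item Theorem \ref{left} is reduced to reflection groups of finite covolume in hyperbolic space. We show that a lowest cell with finitely many left cells is cut out by finitely many walls, and that this is incompatible with finite covolume unless its complement is finite.
\end{enumerate}

Section \ref{prelim} collects the results we quote. Section \ref{tools} develops the first two ingredients and proves Theorem \ref{fibres}. Sections \ref{suff} and \ref{nec} prove the two directions of Theorem \ref{finite}, and Section \ref{leftproof} proves Theorem \ref{left}. Reducible groups are treated in Section \ref{reducible}, and Section \ref{conclusion} lists open problems.

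\section{Preliminaries}\label{prelim}

\subsection{Coxeter groups}\label{groups}
Let $(W,S)$ be a Coxeter system with length function $l$. By a parabolic subgroup we mean a subgroup $W_I$ generated by some $I\subseteq S$. The right descent set of $w$ is $\cR(w)$. Let $V$ be the geometric representation, with basis $\{\alpha_s\}$ and invariant form $(\alpha_s,\alpha_t)=-\cos(\pi/m(s,t))$. Let $V_I$ be the span of the $\alpha_s$ with $s\in I$, and let $\bar V$ be the quotient of $V$ by the radical of the form.

An irreducible group is indefinite exactly when the form takes a negative value. In that case the Perron--Frobenius theorem gives a positive eigenvector for the least eigenvalue of the Gram matrix. Its negative is a vector
\begin{equation}\label{rho}
\rho\in V\quad\text{with}\quad(\rho,\alpha_s)>0\quad\text{for all }s\in S.
\end{equation}
Also $\dim\bar V\ge3$: either some $m(s,t)$ with $s\neq t$ is finite and $V$ contains a positive definite plane, or $W$ is universal of rank at least 3 and the form is nondegenerate.

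Call an indefinite group \emph{hyperbolic} if the form is positive semidefinite on $V_I$ for every $I\subsetneq S$. The form is then nondegenerate, since otherwise a vector of negative norm could be moved into some proper $V_I$ by adding a vector of the radical. By \cite[Sections 6.8--6.9]{Hum}, the form has signature $(|S|-1,1)$, every $u\in V$ with $(u,\alpha_s)\ge0$ for all $s$ satisfies $(u,u)\le0$, and $W$ acts on hyperbolic space as the reflection group of a simplex of finite volume.

Call $W$ \emph{minimal infinite} if it is infinite and its proper parabolic subgroups are finite. Such a group is irreducible, and is either affine or hyperbolic with a compact simplex. Groups of the latter kind have rank at most 5 \cite[Section 6.9]{Hum}.

\subsection{The $\la$-function and Kazhdan--Lusztig cells}
We use the conventions of \cite{LG}. The Hecke algebra $H$ over $\Z[v,v^{-1}]$ has a standard basis $\{T_w\}$, with $T_s^2=1+(v-v^{-1})T_s$. Its Kazhdan--Lusztig basis is $C_w=\sum_{y\le w}p_{y,w}T_y$, where $p_{w,w}=1$ and $p_{y,w}\in v^{-1}\Z[v^{-1}]$ for $y<w$. Write
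\[
C_xC_y=\sum_z h_{x,y,z}C_z .
\]
Then $\la(z)=\max_{x,y}\deg h_{x,y,z}$, and $\gamma_{x,y,z^{-1}}$ denotes the coefficient of $v^{\la(z)}$ in $h_{x,y,z}$. Put $\Delta(z)=-\deg p_{1,z}$ and $\cD=\{z:\la(z)=\Delta(z)\}$.

The preorders $\le_L$ and $\le_R$ are generated by the relations $z\le_Ly$ and $z\le_Rx$ for $h_{x,y,z}\ne0$. Together they generate $\le_{LR}$. Their equivalence classes are the left, right and two-sided cells. Inversion preserves $\la$ and exchanges left and right cells.

The $\la$-function is bounded, by a theorem of Chen and Hu \cite{CH}. The polynomials $p_{y,w}$ and $h_{x,y,z}$ have nonnegative coefficients, by a theorem of Elias and Williamson \cite{EW}. Hence Lusztig's properties P1--P15 hold \cite[Chapters 14--15]{LG}. We need the following consequences; for the last two, see \cite[Propositions 13.8 and 18.4]{LG} as well.

\begin{prop}\label{P}
Let $w,x,y,z\in W$.
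\begin{enumerate}
\item We have $\la(z)\le\Delta(z)$.
\item If $x\le_{LR}y$ then $\la(x)\ge\la(y)$. If $x\le_Ry$ and $\la(x)=\la(y)$, then $x\sim_Ry$.
\item The right cell of $w$ contains exactly one element $d\in\cD$. It is an involution and is the only element of $\cD$ with $\gamma_{w,w^{-1},d}\neq0$. Both $\gamma_{w,w^{-1},d}$ and the leading coefficient of $p_{1,d}$ equal $1$.
\item We have $\gamma_{x,y,z}=\gamma_{y,z,x}$. If this number is nonzero, then $y\sim_Lz^{-1}$.
\item The $\la$-function of $W_I$ is the restriction of that of $W$. If $W_I$ is finite with longest element $w_0$, then $\la(w_0)=l(w_0)$.
\item If $x\sim_Ry$, then $\gamma_{x^{-1},y,z}\ne0$ for some $z$.
\end{enumerate}
\end{prop}

In particular $\la(xyz)\ge\la(y)$ whenever $l(xyz)=l(x)+l(y)+l(z)$. We also quote the known finiteness results.

\begin{prop}\label{known}
Let $W$ be irreducible with diagram $G$.
\begin{enumerate}
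\item \textup{\cite[Proposition 3.8]{L83}} The group $W$ is $\la(1)$-finite if and only if $G$ is a tree with finite weights, at most one of which exceeds $3$. If $W$ is universal, it has $|S|+1$ left cells.
\item \textup{\cite[Theorem 1.1]{GX}} An infinite $W$ is $\la(2)$-finite if and only if $G$ is complete, or of type $\tilde C$ with at least five vertices, or of the form $E_{q,r}$, $F_r$ or $H_r$.
\item \textup{\cite[Theorem 2.2]{L87}, \cite[Theorems 4.8 and 8.1]{L89}} If $W$ is affine, it has finitely many left cells. Its two-sided cells correspond to the unipotent classes of the dual simple group. The $\la$-value of a cell is the dimension of the Springer fibre of its class, and the cell is finite if and only if the class is distinguished.
\end{enumerate}
\end{prop}

\subsection{Parabolic subgroups}
For $I\subseteq S$, let ${}^IW$ be the set of elements that are shortest in their cosets $W_Ix$. Each $w\in W$ factors uniquely as $w=w_Ix$ with $w_I\in W_I$ and $x\in{}^IW$. In the next statement, relations between elements of $W_I$ are taken in $W_I$.

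\begin{prop}\label{parabolic}
Let $I\subseteq S$.
\begin{enumerate}
\item \textup{\cite[Proposition 9.11]{LG}} If $u\sim_Lu'$ in $W_I$ and $x\in{}^IW$, then $ux\sim_Lu'x$.
\item \textup{\cite[Sections 3--4]{Geck}} If $w\le_Ry$ in $W$, then $w_I\le_Ry_I$. Moreover, $C_w$ lies in the sum of the right ideals $C_uH$ with $u\in W_I$ and $u\le_Rw_I$.
\end{enumerate}
\end{prop}

\section{Tools for computation of $\la$}\label{tools}

\subsection{Generalized star operations}
For $x<y$, let $\mu(x,y)=\mu(y,x)$ be the coefficient of $v^{-1}$ in $p_{x,y}$, and let $\mu$ vanish on all other pairs. Then $\mu(x,xs)=1$ for $s\in S$. Moreover \cite{KL},
\begin{equation}\label{edge}
\mu(x,y)\ne0\ \text{ and }\ \cR(x)\not\subseteq\cR(y)\quad\Longrightarrow\quad x\le_Ry .
\end{equation}

Suppose that $3\le m=m(s,t)<\infty$. An \emph{$\{s,t\}$-string} is a sequence of $m-1$ elements of the form $ws,wst,\dots$ or $wt,wts,\dots$, where $s,t\notin\cR(w)$. If $x$ is the $i$th term of a string, let $\tilde x$ be the $(m-i)$th term. The following is due to Kazhdan and Lusztig for $m=3$ and to Lusztig in general.

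\begin{lemma}\label{star}
If $x$ and $y$ lie in $\{s,t\}$-strings and have the same right descent in $\{s,t\}$, then $\mu(\tilde x,\tilde y)=\mu(x,y)$.
\end{lemma}

\begin{proof}
Let the strings be $(x_i)$ and $(y_j)$. Put $a_{ij}=\mu(x_i,y_j)$ if $x_i$ and $y_j$ have the same descent in $\{s,t\}$, and $a_{ij}=0$ otherwise. By \cite[Section 10.4]{L85}, we have $a_{i-1,j}+a_{i+1,j}=a_{i,j-1}+a_{i,j+1}$, where undefined terms are zero. So $(a_{ij})$ commutes with the adjacency matrix of a path. That matrix has distinct eigenvalues, so $(a_{ij})$ is a polynomial in it. Hence $a_{ij}=a_{m-i,m-j}$.
\end{proof}

\subsection{Soergel bimodules and polynomials}
Let $\mathfrak h$ be the real realization of $W$ used in \cite{EW,EWrel,Wil}. It has linearly independent roots $\alpha_s\in\mathfrak h^*$ and coroots $\alpha_s^\vee\in\mathfrak h$, with $\langle\alpha_s,\alpha_t^\vee\rangle=2(\alpha_s,\alpha_t)$. We identify $V$ with the span of the roots. An element of $\mathfrak h^*$ or $\mathfrak h$ is \emph{dominant} if it is strictly positive on all simple coroots or roots, respectively. Let $R=\Sym(\mathfrak h^*)$, and let $R_j$ be the space of homogeneous polynomials of degree $j$. In the grading of bimodules, $R_j$ has degree $2j$.

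The assignments $v\mapsto1$ and $T_s\mapsto-s$ define a ring homomorphism $H\to\R[W]$. It sends the Kazhdan--Lusztig basis to the basis
\[
c_w=\sum_{y\le w}(-1)^{l(y)}p_{y,w}(1)\,y
\]
of the group algebra, which acts on $R$.

Let $B_w$ be the indecomposable self-dual Soergel bimodule of $w$. We write tensor products over $R$ as juxtaposition, and $X(i)$ for the shift with $X(i)^j=X^{i+j}$. We use the following results.

\begin{enumerate}
\item[(S1)] \cite{EW} The split Grothendieck ring is $H$, with $[B_w]=C_w$. The multiplicity of $B_z(i)$ in $B_xB_y$ is the coefficient of $v^i$, or equally of $v^{-i}$, in $h_{x,y,z}$. There are no endomorphisms of $B_z$ of negative degree, and those of degree zero are scalars.

\item[(S2)] \cite{EW,Wil} Let $B_z^!$ and $B_z^*$ be the largest submodule and quotient of $B_z$ on which the two actions of $R$ agree. They are free, of graded ranks $p_{1,z}(v^{-1})$ and $p_{1,z}(v)$. Bimodule maps $R\to B_z$ correspond to elements of $B_z^!$, and bimodule maps $B_z\to R$ to $R$-linear forms on $B_z^*$. So nonzero maps in either direction have degree at least $\Delta(z)$.

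\item[(S3)] \cite{EWcalc} Soergel bimodules have a planar diagrammatic presentation that is invariant under isotopy, and so form a pivotal category. The dual of $B_w$ is $B_{w^{-1}}$. For $B_s=R\otimes_{R^s}R(1)$, the cup $R\to B_sB_s$ and the cap $B_sB_s\to R$ are
\[
1\mapsto\tfrac12(\alpha_s\otimes1\otimes1+1\otimes1\otimes\alpha_s),\qquad
f_1\otimes f_2\otimes f_3\mapsto f_1\,\frac{f_2-sf_2}{\alpha_s}\,f_3 .
\]

\item[(S4)] (Relative hard Lefschetz \cite{EWrel}.) Let $m_f$ be multiplication by $f\in R$ between the two factors of $B_xB_y$. If $\rho\in\mathfrak h^*$ is dominant, then $m_{\rho^i}$ induces an isomorphism from the multiplicity space of $B_z(i)$ to that of $B_z(-i)$, for all $z$ and all $i\ge0$.

\item[(S5)] (Local hard Lefschetz \cite[Theorem 1.1]{Wil}.) Let $\rho^\vee\in\mathfrak h$ be dominant, and let $R\to\R[\zeta]$ be restriction to the line through $\rho^\vee$. Then the natural map $\R[\zeta]\otimes_RB_z^!\to\R[\zeta]\otimes_RB_z^*$ is injective. Its cokernel $K$ has the property that $\zeta^i:K^{-i-1}\to K^{i-1}$ is bijective for all $i\ge0$.
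\end{enumerate}

\begin{lemma}\label{loop}
For $f\in R$, the composite
\[
R\xrightarrow{\ \mathrm{cup}\ }B_wB_{w^{-1}}\xrightarrow{\ m_f\ }B_wB_{w^{-1}}\xrightarrow{\ \mathrm{cap}\ }R
\]
is multiplication by $c_wf$.
\end{lemma}

\begin{proof}
For any Soergel bimodule $X$, let $t_X(f)\in R$ be the corresponding composite. This is a pivotal trace. Hence $t_X$ depends only on the isomorphism class of $X$, is unchanged by shifts, and satisfies $t_{X\oplus Y}=t_X+t_Y$ and $t_{XY}=t_X\circ t_Y$. We obtain an action of $H$ on $R$ in which $v$ acts as $1$. By (S3), $C_s$ acts as $1-s=c_s$. The elements $C_s$ generate $H$, so $C_w$ acts as $c_w$.
\end{proof}

Let $d\in\cD$ and $n=\la(d)$. By (S2) and Proposition \ref{P}(3), there are nonzero maps $\eta_d:R\to B_d$ and $\varepsilon_d:B_d\to R$ of degree $n$, each unique up to a scalar. Put $\pi_d=\varepsilon_d\eta_d(1)\in R_n$.

\begin{lemma}\label{nonzero}
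If $\rho^\vee$ is dominant, then $\pi_d(\rho^\vee)\ne0$.
\end{lemma}

\begin{proof}
A homogeneous basis of $B_d^*$ consists of one element $e$ of degree $-n$ and other elements with degrees in $\{-n-2,-n-4,\dots\}$. We may take $\varepsilon_d$ to be the coordinate of $e$. The image of $\eta_d(1)$ in $\R[\zeta]\otimes_RB_d^*$ therefore has the form
\[
\pi_d(\rho^\vee)\,\zeta^ne+\zeta^{n+1}b,\qquad\deg b=-n-2 .
\]
This image is nonzero by (S5), since $\eta_d(1)$ belongs to a basis of $B_d^!$. Suppose that $\pi_d(\rho^\vee)=0$. Then $b\ne0$. As $B_d^!$ vanishes in negative degrees, $b$ has nonzero image in $K^{-n-2}$. This image is killed by $\zeta^{n+1}$, contrary to (S5).
\end{proof}

The next proof uses relative hard Lefschetz at a distinguished involution. That idea comes from the proof of rigidity of asymptotic Hecke categories in \cite{EWrel}.

\begin{thm}\label{formula}
Let $W$ be any Coxeter group, let $w\in W$, and put $n=\la(w)$.
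\begin{enumerate}
\item We have $c_wR_j=0$ for $j<n$.
\item If $\rho\in\mathfrak h^*$ and $\rho^\vee\in\mathfrak h$ are dominant, then $(c_w\rho^n)(\rho^\vee)\ne0$.
\item Let $y\in W$, and let $f\in R_n$ lie in the ideal of $R$ generated by the subspaces $c_zR$ with $z\le_{LR}y$. If $c_wf\ne0$, then $w\le_{LR}y$.
\end{enumerate}
In particular, $\la(w)$ is the least $j\ge0$ for which
\[
\sum_{y\le w}(-1)^{l(y)}p_{y,w}(1)\,\langle y\rho,\rho^\vee\rangle^j\ne0 .
\]
\end{thm}

\begin{proof}
Let $d\in\cD$ lie in the right cell of $w$. Fix a decomposition of $B_wB_{w^{-1}}$ into indecomposable summands. If the cup has a nonzero component in a summand $B_z(i)$, then
\[
i\ge\Delta(z)\ge\la(z)\ge i
\]
by (S2), Proposition \ref{P}(1) and (S1). So $z\in\cD$ and $\gamma_{w,w^{-1},z}\ne0$, which forces $z=d$ and $i=n$. The summand $B_d(n)$ occurs exactly once. The cup is nonzero, so it is a nonzero multiple of $\eta_d$ followed by the inclusion of $B_d(n)$. In the same way, the cap is the projection to the unique summand $B_d(-n)$ followed by a nonzero multiple of $\varepsilon_d$.

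For $f\in R_j$, the component of $m_f$ between these two summands is an endomorphism of $B_d$ of degree $2j-2n$. It vanishes if $j<n$, so Lemma \ref{loop} gives (1). If $j=n$, it is a scalar $\lambda(f)$, and
\[
c_wf=\kappa\,\lambda(f)\,\pi_d
\]
for a constant $\kappa\ne0$. Now $\lambda(\rho^n)\ne0$ by (S4), and Lemma \ref{nonzero} gives (2).

In (3), Lemma \ref{loop} shows that multiplication by $f$ on $R$ factors through a direct sum $X$ of shifts of bimodules $B_zB_{z^{-1}}$ with $z\le_{LR}y$. Hence $m_f$ factors through $B_wXB_{w^{-1}}$. Since $\lambda(f)\ne0$, a shift of $B_d$ is a summand of $B_wXB_{w^{-1}}$. Therefore $w\sim_Rd\le_{LR}y$.
\end{proof}

\subsection{Harmonic polynomials}
For the rest of this section, $W$ is indefinite. Let $P=\Sym(\bar V)$, with homogeneous parts $P_n$. Let $q\in P_2$ be the invariant defined by the form, and let $Y_n\subseteq P_n$ be the kernel of the Laplacian. Since $\dim\bar V\ge3$, the classical theory of harmonic polynomials \cite[Section 5.6]{GW} gives three facts:
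\begin{itemize}
\item $P_n=Y_n\oplus qP_{n-2}$;
\item $Y_n$ is an absolutely irreducible representation of $O(\bar V)$;
\item $Y_n\otimes\mathbb C$ is spanned by the powers $\xi^n$ of the isotropic vectors $\xi\in\bar V\otimes\mathbb C$.
\end{itemize}
For $n=2$ and simply laced trees with three arms, a closely related module is studied in \cite{GX3}.

\begin{prop}\label{harmonic}
The space $Y_n$ is an irreducible $W$-module. We have $c_wY_n=0$ if $\la(w)>n$, and $c_wY_n\ne0$ if $\la(w)=n$.
\end{prop}

\begin{proof}
By the theorem of Benoist and de la Harpe (\cite{BH}; see also \cite[Theorem 5]{Cor}), $W$ is Zariski dense in the group of isometries of $V$ that fix the radical pointwise. That group maps onto $O(\bar V)$, so $Y_n$ is irreducible under $W$.

The $W$-module $P$ is a quotient of $\Sym(V)\subseteq R$. So $c_wP_j=0$ for $j<\la(w)$, by Theorem \ref{formula}(1). Now let $\la(w)=n$. Choose $\rho=\sum r_s\alpha_s$ as in \eqref{rho}, and put $\rho^\vee=\sum r_s\alpha_s^\vee$. Both are dominant, and $\rho^\vee$ vanishes on the radical of $V$. Evaluation at $\rho^\vee$ thus factors through $P$, and Theorem \ref{formula}(2) gives $c_wP_n\ne0$. Since $c_w(qP_{n-2})=q\,c_wP_{n-2}=0$, we get $c_wY_n\ne0$.
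\end{proof}

\begin{proof}[Proof of Theorem \ref{fibres}]
One direction is Proposition \ref{P}(2). For the other, let $n=\la(x)\ge k=\la(y)$. The elements $c_z$ with $z\le_{LR}y$ span a two-sided ideal of $\R[W]$. By Proposition \ref{harmonic}, it acts nontrivially on the irreducible module $Y_k$. Hence
\[
Y_k=\sum_{z\le_{LR}y}c_zY_k .
\]
Also $Y_n\subseteq P_{n-k}Y_k$, because $\xi^n=\xi^{n-k}\xi^k$. So every element of $Y_n$ has a lift to $\Sym^n(V)$ that lies in the ideal of Theorem \ref{formula}(3). Choose an element of $Y_n$ not killed by $c_x$. Its lift is not killed by $c_x$ either, so $x\le_{LR}y$.
\end{proof}

\subsection{Passing to parabolic subgroups}

\begin{lemma}\label{derivative}
Let $I\subsetneq S$ be such that $W_I$ is affine or hyperbolic. For $k\le n$, there is a surjective homomorphism of $W_I$-modules $\partial:Y_n\to Y_k$.
\end{lemma}

\begin{proof}
We claim that the image of $V_I$ in $\bar V$ is a proper subspace. If $W_I$ is affine, this holds because the form is semidefinite on $V_I$. Suppose that $W_I$ is hyperbolic, and let $s\notin I$. If $\alpha_s$ were congruent to some $u\in V_I$ modulo the radical, then $(-u,\alpha_t)\ge0$ for all $t\in I$. By Section \ref{groups} we would have $(u,u)\le0$, whereas $(\alpha_s,\alpha_s)=1$. This proves the claim.

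Choose a nonzero $e\in\bar V$ orthogonal to $V_I$. It is fixed by $W_I$. The derivation $\partial_e$ of $P$ extending $u\mapsto(e,u)$ commutes with $W_I$ and with the Laplacian, and
\[
\partial_e\xi^j=j\,(e,\xi)\,\xi^{j-1}.
\]
The complex isotropic cone is irreducible and lies in no hyperplane. So its points with $(e,\xi)\ne0$ are Zariski dense in it, and $\partial_eY_j=Y_{j-1}$ for $j\ge1$. Take $\partial=\partial_e^{\,n-k}$.
\end{proof}

\begin{prop}\label{descent}
Let $I\subsetneq S$ be such that $W_I$ is affine or hyperbolic, and suppose that $\Omega_n\ne\emptyset$.
\begin{enumerate}
\item For each $u\in W_I$ with $\la(u)\le n$, there is $w\in\Omega_n$ with $w_I\sim_Ru$ in $W_I$.
\item If $\Omega_n$ contains finitely many right cells, then $W_I$ has finitely many right cells of $\la$-value at most $n$.
\item If $\Omega_n$ is finite, then $W_I$ has finitely many elements of $\la$-value at most $n$.
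\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $k=\la(u)$, and take $\partial$ from Lemma \ref{derivative}. The elements $c_x$ with $\la(x)\ge n$ span an ideal, so Proposition \ref{harmonic} gives $Y_n=\sum_{x\in\Omega_n}c_xY_n$. Since $c_uY_k\ne0$, there is $x\in\Omega_n$ with $\partial(c_uc_xY_n)\ne0$. Expanding the product $c_uc_x$, we find $w$ with
\[
h_{u,x,w}\ne0\qquad\text{and}\qquad\partial(c_wY_n)\ne0 .
\]
The first condition gives $\la(w)\ge n$ and the second gives $\la(w)\le n$, so $w\in\Omega_n$. The first also gives $w\le_Ru$, and hence $w_I\le_Ru$ by Proposition \ref{parabolic}(2). By the same proposition,
\[
0\ne\partial(c_wY_n)\subseteq\sum_{u'\in W_I,\ u'\le_Rw_I}c_{u'}Y_k .
\]
So some $u'\le_Rw_I$ has $\la(u')\le k$. Then $k\ge\la(u')\ge\la(w_I)\ge\la(u)=k$, and $w_I\sim_Ru$ by Proposition \ref{P}(2).

(2) This follows from (1), since $w\sim_Rw'$ implies $w_I\sim_Rw'_I$.

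(3) The set $U=\{w_I:w\in\Omega_n\}$ is finite. By Proposition \ref{parabolic}(1), it is a union of left cells of $W_I$. Let $u\in W_I$ with $\la(u)\le n$, and use (1) to choose $u'\in U$ with $u\sim_Ru'$. By Proposition \ref{P}(6), applied in $W_I$, we have $\gamma_{u^{-1},u',z}\ne0$ for some $z\in W_I$. Proposition \ref{P}(4) gives $z^{-1}\in U$ and $h_{u',z,u}\ne0$. Thus $C_u$ occurs in one of the finitely many products $C_{u'}C_z$ with $u',z^{-1}\in U$.
\end{proof}

\section{Proof of Theorem \ref{finite}: the listed cells are finite}\label{suff}

Each set listed in Theorem \ref{finite} is nonempty by Proposition \ref{P}(5), and so is a two-sided cell by Theorem \ref{fibres}. In view of Proposition \ref{known}, it remains to prove the following.

\begin{prop}\label{En}
For every $r\ge8$, the Coxeter group of type $E_r$ has finitely many elements of $\la$-value at most $3$.
\end{prop}

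We use the classical Cremona action of this group and Noether's reduction of the degree; see \cite{Dol}. The generators $s_0,\dots,s_{r-1}$ act on integer vectors $\lambda=(d;m_1,\dots,m_r)$. Put
\[
\lambda_0=d-m_1-m_2-m_3,\qquad\lambda_i=m_i-m_{i+1}\quad(1\le i<r).
\]
Then $s_0$ adds $\lambda_0$ to each of $d,m_1,m_2,m_3$, and $s_i$ exchanges $m_i$ and $m_{i+1}$ for $i\ge1$. We use exponents for repeated entries and omit trailing zeros.

The map $\lambda\mapsto(\lambda_i)_i$ is an equivariant map to $V^*$. It sends $\omega=(0;0^{r-1},-1)$ to the fundamental weight of $s_{r-1}$. So the stabilizer of $\omega$ is $W_I$ with $I=S\setminus\{s_{r-1}\}$, which has type $E_{r-1}$. Each $\lambda\in W\omega$ equals $x\omega$ for a unique $x$ that is shortest in $xW_I$, and $s_ix<x$ if and only if $\lambda_i<0$. Put $\la(\lambda)=\la(x)$.

Write $\lambda\to\lambda'$ if $\lambda'$ is obtained from $\lambda$ by repeatedly applying generators whose current coordinate is negative. In that case $\la(\lambda)\ge\la(\lambda')$. If $(m_1,\dots,m_r)$ has four disjoint pairs of adjacent entries with $m_i<m_{i+1}$, then $x$ has four commuting left descents, so $\la(\lambda)\ge4$.

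\begin{lemma}\label{bad}
Whenever one of the vectors
\[
(3;2,1^2,0^2,1^4),\quad(4;2^3,0,1^5),\quad(5;2^3,0,2^3,1^2),\quad(6;3,2^2,0^2,2^5)
\]
lies in $W\omega$, its $\la$-value is at least $4$.
\end{lemma}

\begin{proof}
We have
\begin{align*}
(3;2,1^2,0^2,1^4)&\to(2;1,0^4,1^4),\\
(4;2^3,0,1^5)&\to(2;0^4,1^5),\\
(5;2^3,0,2^3,1^2)&\to(4;1^3,0,2^3,1^2)\to(4;2^3,1^3,0,1^2)\to(2;0^3,1^3,0,1^2),\\
(6;3,2^2,0^2,2^5)&\to(5;2,1^2,0^2,2^5).
\end{align*}
Now move larger entries to the left past smaller ones. In the first three cases we reach the consecutive entries $0,1,0,1,0,1,0,1$, and in the last we reach $1,2,1,2,0,2,0,2$.
\end{proof}

\begin{lemma}\label{list}
If $\lambda\in W\omega$ and $\la(\lambda)\le3$, then up to a permutation of the $m_i$, the vector $\lambda$ is one of
\[
\omega,\quad(1;1^2),\quad(2;1^5),\quad(3;2,1^6),\quad(4;2^3,1^5),\quad(5;2^6,1^2),\quad(6;3,2^7).
\]
\end{lemma}

\begin{proof}
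We use induction on the length of the element $x$ attached to $\lambda$. We may assume that $\lambda\ne\omega$ and that the $m_i$ are weakly decreasing. Then $\lambda_0<0$. By induction,
\[
\lambda'=s_0\lambda=(d;a,b,c,m_4,\dots,m_r)
\]
is a permutation of the listed vector with first entry $d$. We have $a\ge b\ge c$ and $a+b+c<d$. The third multiplicity of $\lambda$ is $d-a-b$, so $d-a-b\ge m_4$.

If $d\le2$, then $(d;a,b,c)$ is $(0;0,0,-1)$, $(1;0,0,0)$, $(2;1,0,0)$ or $(2;0,0,0)$. Accordingly, $\lambda$ is $(1;1^2)$, $(2;1^5)$, $(3;2,1^6)$ or $(4;2^3,1^5)$.

If $d\ge3$ and $c>0$, then $(d;a,b,c)$ is $(4;1,1,1)$ or $(5;2,1,1)$. Accordingly, $\lambda$ is $(5;2^6,1^2)$ or $(6;3,2^7)$.

Suppose finally that $d\ge3$ and $c=0$. If $d$ is $3$ or $6$, then $b=0$ too, because the other candidates $(3;1,1,0)$, $(6;3,2,0)$ and $(6;2,2,0)$ violate $d-a-b\ge m_4$. In every case, by moving zeros to the right and sorting the positive entries, we see that $\lambda'\to\lambda''$, where $\lambda''$ is the vector of Lemma \ref{bad} with first entry $d$. This contradicts $\la(\lambda)\le3$.
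\end{proof}

\begin{proof}[Proof of Proposition \ref{En}]
The group of type $E_8$ is finite, so let $r>8$ and $\la(w)\le3$. Write $w=xu$ with $u\in W_I$ and $x$ shortest in $xW_I$. The lengths add, so $\la(x)\le3$ and $\la(u)\le3$. There are finitely many choices for $x$ by Lemma \ref{list}, and finitely many for $u$ by induction on $r$.
\end{proof}

\section{Proof of Theorem \ref{finite}: all other cells are infinite}\label{nec}

By Proposition \ref{descent}, we need to find infinite cells of small $\la$-value in the minimal infinite groups. Only $H_5$ requires a new calculation.

\subsection{A lemma with $\mu$-coefficient computations}
The transport of $\mu$-coefficients along strings in the following proof is modelled on \cite[Section 5.3]{GX}.

\begin{lemma}\label{H5}
The Coxeter group of type $H_5$ has infinitely many elements of $\la$-value $3$.
\end{lemma}

\begin{proof}
Name the generators $1,\dots,5$ along the path, with $m(1,2)=5$. Let $\phi=2\cos(\pi/5)$, so that $\phi^2=\phi+1$. We follow elements by the numbers game \cite[Section 4.3]{BB}. The \emph{position} of $w$ is the vector whose $i$th entry is the sum of the coordinates of $w\alpha_i$. This entry is negative exactly when $i\in\cR(w)$. Right multiplication by $i$ adds $2\cos(\pi/m(i,j))$ times the $i$th entry to the $j$th entry for each $j\neq i$, and then negates the $i$th entry.

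Call $x$ \emph{good} if its position is $(-a,b,-c,d,-e)$ with
\[
a,c,e>0,\qquad b>\phi a,\qquad b>c,\qquad d>c,\qquad d>e .
\]
The element $135$ has position $(-1,2+\phi,-1,3,-1)$, so it is good, and its $\la$-value is $3$. For a good element $x$, put $y=x\,421232$ and $x'=y\,412135$. It suffices to show that $x'$ is good, that $l(x')=l(x)+12$, and that $x'\sim_Rx$.

Put $g=d-c$, $u=\phi^2b-\phi a$ and $k=\phi(u+g)$. Then $g>0$ and $k>u>b$. Define positive numbers
\begin{gather*}
a'=\phi(u-b)+g,\qquad c'=k-c,\qquad e'=u-c+d-e,\\
b'=c'+b-\phi a,\qquad d'=e'+k-u .
\end{gather*}
The successive positions are as follows. An entry is negative exactly when it is displayed with a leading minus sign.
\[
\begin{array}{l|ccccc}
x&-a&b&-c&d&-e\\
x4&-a&b&g&-d&d-e\\
x42&\phi b-a&-b&b+g&-d&d-e\\
x421&-(\phi b-a)&u-b&b+g&-d&d-e\\
x4212&b-\phi a&-(u-b)&u+g&-d&d-e\\
x42123&b-\phi a&b+g&-(u+g)&u-c&d-e\\ \hline
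y&u+\phi g&-(b+g)&-(u-b)&u-c&d-e\\
y4&u+\phi g&-(b+g)&b-c&-(u-c)&e'\\
y41&-(u+\phi g)&k-b&b-c&-(u-c)&e'\\
y412&a'&-(k-b)&c'&-(u-c)&e'\\
y4121&-a'&b-\phi a&c'&-(u-c)&e'\\
y41213&-a'&b'&-c'&k-u&e'\\ \hline
x'&-a'&b'&-c'&d'&-e'
\end{array}
\]
Every step increases the length. The element $x'$ is good, because
\[
b'-\phi a'=b-c,\quad b'-c'=b-\phi a,\quad d'-c'=d-e,\quad d'-e'=k-u .
\]

The signs show that in each block of six rows, the first two rows form a $\{3,4\}$-string, the middle four form a $\{1,2\}$-string, and the last two form a $\{3,4\}$-string. The same holds for the first block with $x'$ in place of $x$. Apply Lemma \ref{star} for $\{3,4\}$, $\{1,2\}$ and $\{3,4\}$ in turn. This gives
\begin{align*}
1&=\mu(x42123,y)=\mu(x4212,y4)=\mu(x4,y4121)=\mu(x,y41213),\\
1&=\mu(y41213,x')=\mu(y4121,x'4)=\mu(y4,x'4212)=\mu(y,x'42123).
\end{align*}
The common descents used are $3,2,4$ in the first line and $3,1,4$ in the second. Now $5\in\cR(x)\setminus\cR(y41213)$ and $2\in\cR(y)\setminus\cR(x'42123)$. By \eqref{edge},
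\[
x\le_Ry41213\le_Ry\le_Rx'42123\le_Rx'\le_Rx .
\]
Hence $x'\sim_Rx$.
\end{proof}

\subsection{Minimal infinite groups}

\begin{prop}\label{minimal}
Let $W$ be minimal infinite, and let $k$ be least such that $\Omega_k$ is infinite. Then $k=4$ in type $E_9$, $k=3$ in types $E_{3,3}$, $F_5$ and $H_5$, and $k\le2$ in all other types.
\end{prop}

\begin{proof}
By Proposition \ref{known}(1) and (2), we have $k\ge3$ exactly when the diagram is of the form $E_{q,r}$, $F_r$ or $H_r$. The minimal infinite diagrams of these forms are $E_9=\tilde E_8$, $E_{3,3}=\tilde E_7$, $F_5=\tilde F_4$ and $H_5$. Lemma \ref{H5} deals with $H_5$.

The simple groups of types $F_4$, $E_7$ and $E_8$ have unipotent classes with Bala--Carter labels $B_3$, $E_6$ and $E_7$, respectively. These classes are not distinguished. Their centralizers have dimensions $10$, $13$ and $16$ \cite[Section 13.1]{Car}, so their Springer fibres have dimensions $3$, $3$ and $4$. Proposition \ref{known}(3) gives the required upper bounds for $k$. Finally, $k\ge4$ in type $E_9$ by Proposition \ref{En}.
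\end{proof}

\subsection{Finishing the proof}
Let $W$ be as in Theorem \ref{finite}. By Theorem \ref{fibres}, a finite two-sided cell is a finite nonempty set $\Omega_n$. If $n\le2$, then it is on our list by Proposition \ref{known}, since $\Omega_2$ is empty when $G$ is complete \cite[Section 4.1]{GX}.

Suppose that $n\ge3$. By hypothesis, every minimal infinite parabolic subgroup $W_I$ is proper. By Proposition \ref{descent}(3), it has finitely many elements of $\la$-value at most $n$. Proposition \ref{minimal} now shows that $n=3$ and that every such $W_I$ has type $E_9$. Thus every induced subdiagram of $G$ of infinite type contains $E_9$.

An induced cycle has infinite type and does not contain $E_9$. So $G$ is a tree, and it has a vertex $s$ of degree at least $3$. Suppose that some edge has weight greater than $3$. Take the path that starts at $s$ and ends with that edge, together with two further neighbours of $s$. This subdiagram has infinite type. Its underlying graph is of type $D$, so it does not contain $E_9$, a contradiction.

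Hence $G$ is a simply laced tree containing none of $\tilde D_m$, $\tilde E_6$ and $\tilde E_7$. It therefore has a single branch vertex, of degree $3$. Its shortest arm has one vertex and its next shortest has at most two. Since $G$ contains $E_9$, it is of the form $E_r$. This proves Theorem \ref{finite}. \qed

\section{Proof of Theorem \ref{left}}\label{leftproof}

Finite, affine and universal groups have finitely many left cells by Proposition \ref{known}. Let $W$ be indefinite, and let $N$ be the maximum of $\la$ on $W$. By Theorem \ref{fibres}, the lowest two-sided cell is $\Omega_N$. We may count right cells instead of left cells.

\subsection{Cells and walls}
We identify $W$ with the set of chambers of its Coxeter complex.

\begin{lemma}\label{walls}
Suppose that $\Omega_N$ contains finitely many right cells. Then there is a finite set $\mathcal A$ of walls such that, if no wall of $\mathcal A$ separates $w$ and $w'$, then $w\in\Omega_N$ if and only if $w'\in\Omega_N$.
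\end{lemma}

\begin{proof}
Write $T_xT_y=\sum_zf_{x,y,z}T_z$. The transition matrices between the two bases of $H$ are congruent to the identity modulo $v^{-1}\Z[v^{-1}]$, and every $h_{x,y,z}$ has degree at most $N$. Hence
\[
f_{x,y,z}\equiv h_{x,y,z}\pmod{v^{N-1}\Z[v^{-1}]}.
\]
By Proposition \ref{P}(3), the set $\cD\cap\Omega_N$ is finite. If $w\in\Omega_N$, then $\gamma_{d,w,w^{-1}}=\gamma_{w,w^{-1},d}=1$ for some $d$ in this set, so $\deg h_{d,w,w}=N$. Conversely, $\deg h_{d,w,w}=N$ implies $\la(w)=N$. Therefore
\begin{equation}\label{test}
w\in\Omega_N\iff\deg f_{d,w,w}=N\ \text{ for some }d\in\cD\cap\Omega_N .
\end{equation}

Let $L$ be the greatest length of an element of $\cD\cap\Omega_N$. Let $\mathcal A$ consist of the walls of the reflections $u^{-1}su$ with $s\in S$ and $l(u)<L$. The product $T_sT_{uw}$ is $T_{suw}$ if $suw>uw$, and is $T_{suw}+(v-v^{-1})T_{uw}$ otherwise. For fixed $s$ and $u$, which case occurs depends only on the side of the wall of $u^{-1}su$ on which $w$ lies. Multiply $T_w$ by the letters of a reduced word of $d$, one at a time. We obtain $T_dT_w=\sum_ug_uT_{uw}$, where the $g_u$ depend only on $d$ and on the position of $w$ relative to $\mathcal A$. Since $f_{d,w,w}=g_1$, the lemma follows from \eqref{test}.
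\end{proof}

\subsection{Hyperbolic groups}

\begin{lemma}\label{cofinite}
If $W$ is hyperbolic and $\Omega_N$ contains finitely many right cells, then $W\setminus\Omega_N$ is finite.
\end{lemma}

\begin{proof}
Use the Klein model, in which hyperbolic space is an open ball $D$ in Euclidean space and the walls are pieces of affine hyperplanes. Fix a point $o$ in the interior of the fundamental chamber. Since $W$ has finite covolume, the orbit $Wo$ accumulates at every point of $\partial D$.

The same is true of $\Omega_No$. Indeed, fix $x\in\Omega_N$. For any $w$, the Demazure product of $w$ and $x$ can be written as $wx'$ with $l(x')\le l(x)$. It can also be written as $w'x$ with $l(w'x)=l(w')+l(x)$, so it lies in $\Omega_N$. Thus every point of $Wo$ is within a bounded hyperbolic distance of $\Omega_No$.

Extend the walls in Lemma \ref{walls} to affine hyperplanes. Their complement has finitely many components, each an open convex polyhedron. Suppose that $W\setminus\Omega_N$ is infinite. Then some component $Q$ contains the interiors of infinitely many chambers and is disjoint from $\Omega_No$. In particular, $Q\cap D$ has infinite hyperbolic volume. A polytope with vertices in the closed ball has finite hyperbolic volume, so $Q\not\subseteq D$. Being open and convex, $Q$ is therefore a neighbourhood of some point of $\partial D$. But then $Q$ meets $\Omega_No$, a contradiction.
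\end{proof}

\begin{prop}\label{hyperbolic}
If $W$ is hyperbolic and not universal, then $\Omega_N$ contains infinitely many right cells.
\end{prop}

\begin{proof}
By Lemma \ref{cofinite}, it suffices to find $k<N$ with $\Omega_k$ infinite. Since $W$ is not universal, $N\ge2$ by Proposition \ref{P}(5). If some weight is infinite, take $k=1$. Otherwise $N\ge3$, and we take $k$ from Proposition \ref{minimal}, applied to a minimal infinite parabolic subgroup. If $k\le2$, we are done. If $k$ is $3$ or $4$, then that subgroup contains one of type $A_3$, so $N\ge6$.
\end{proof}

\subsection{Finishing the proof}
Let $W$ be indefinite and not universal. We first find $I\subseteq S$ such that $W_I$ is hyperbolic and not universal. If all weights are finite, take $I$ minimal such that the form takes a negative value on $V_I$.

Otherwise, extend an edge of infinite weight to a maximal subset $J\subseteq S$ with $W_J$ universal. Then $J\ne S$, so some $u\notin J$ is adjacent to a vertex of $J$. By maximality, $m(u,s)$ is finite for some $s\in J$. Choose $t\in J\setminus\{s\}$ such that $u$ is adjacent to $s$ or $t$. The diagram on $I=\{s,t,u\}$ is connected, has rank three and has an edge of infinite weight. So $W_I$ is hyperbolic, and it is not universal.

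By Proposition \ref{hyperbolic}, the lowest cell of $W_I$ contains infinitely many right cells. If $I=S$, we are done. If $I\ne S$, these cells have $\la$-value at most $N$, so $\Omega_N$ contains infinitely many right cells by Proposition \ref{descent}(2). This proves Theorem \ref{left}. \qed

\section{Reducible Coxeter groups}\label{reducible}

\begin{corollary}
A Coxeter group has finitely many left cells if and only if each of its irreducible components is finite, affine or universal. Its finite two-sided cells are the products of finite two-sided cells of its components.
\end{corollary}

\begin{proof}
The Hecke algebra of $W_1\times W_2$ is the tensor product of the two Hecke algebras, and $C_{(x,y)}=C_x\otimes C_y$. So each of the three preorders is a product preorder, and cells are products of cells. Now apply Theorem \ref{left}.
\end{proof}

\section{Concluding remarks}\label{conclusion}

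\subsection{Compact simplex groups}
Proposition \ref{descent} gives no information when $W$ itself is minimal infinite. We expect the list in Theorem \ref{finite} to be correct for these groups as well. By Proposition \ref{minimal}, it would suffice to show that in an indefinite group every two-sided cell below an infinite one is infinite. A proof must use indefiniteness, because a group of type $\tilde C$ with at least five generators has $\Omega_1$ infinite and $\Omega_2$ finite.

\subsection{The values of $\la$}
Theorem \ref{fibres} reduces the enumeration of the two-sided cells of an indefinite group to finding the set of values of $\la$. We have not determined this set. For indefinite groups, Lusztig's conjecture that every two-sided cell meets a finite parabolic subgroup \cite[Section 13.12]{LG} is now equivalent to a numerical statement: every value of $\la$ is attained on a finite parabolic subgroup.

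\subsection{Left cells in the other two-sided cells}
The cell $\Omega_1$ always contains finitely many left cells, whereas the lowest cell of a non-universal indefinite group contains infinitely many. It would be interesting to know whether a nonempty $\Omega_n$ in an indefinite group contains finitely many left cells exactly when $\Omega_0,\dots,\Omega_{n-1}$ are all finite.

\end{document}
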